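\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GW}{GW}

\begin{document}

\title{Symplectic homology of smooth divisor complements via counts of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
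Let $\Sigma$ be a smooth symplectic hypersurface in a closed symplectic manifold $X$, dual to a positive multiple of the symplectic class. We compute the integral symplectic homology of $X\setminus\Sigma$ for every such pair. It is the homology of the cone of a pencil $xc-\ell$, where $c$ is the intersection form of $X\setminus\Sigma$ and $\ell$ counts spheres in $X$ that meet $\Sigma$ once.

This removes the monotonicity and Morse-theoretic hypotheses from a theorem of Diogo and Lisi. It also determines the action of the Borman--Sheridan class and gives a criterion for vanishing. The proof rests on an exact triangle relating the Floer complexes of three consecutive slopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Symplectic homology \cite{Vit} is a basic invariant of Liouville domains, and it is rarely possible to compute it from the definition. One class of domains for which a general formula can be hoped for comes from \emph{symplectic hyperplane sections}. These are closed symplectic submanifolds $\Sigma$ of codimension two in a closed connected symplectic manifold $(X^{2n},\omega)$, with $[\Sigma]$ Poincar\'e dual to $K[\omega]$ for some $K>0$. Smooth ample divisors and Donaldson divisors are examples. The complement $W=X\setminus\Sigma$ is the interior of a Liouville domain, whose boundary $Y$ is a circle bundle over $\Sigma$. We grade its symplectic homology cohomologically and modulo $2$, writing $SH^*(W)=SH_{n-*}(W)$.

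There is a spectral sequence from $H^*(W)\oplus\bigoplus_{k\ge1}H^*(Y)$ to $SH^*(W)$ \cite[(3.2)]{SeiB}. The problem is to recover its differentials from holomorphic curves in $X$. Diogo and Lisi \cite{DL} did this when $X$ and $\Sigma$ are monotone. If $\Sigma$ and $W$ also carry perfect Morse functions, their differential is given by Gromov--Witten invariants of $\Sigma$ and relative invariants of $(X,\Sigma)$. Their method uses monotonicity to exclude multiply covered curves.

We solve the problem with none of these hypotheses. It turns out that the only curves needed are the \emph{lines}, meaning the spheres whose intersection number with $\Sigma$ is $1$. Lines have the least possible area, so their moduli spaces are closed manifolds and their Gromov--Witten invariants are defined over $\Z$. For a field $\Bbbk$, define $c,\ell\colon H_*(W;\Bbbk)\to H^*(W;\Bbbk)$ by
\begin{equation}\label{E:forms}
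\langle c\,\alpha,\beta\rangle=\alpha\cdot\beta,
\qquad
\langle \ell\,\alpha,\beta\rangle=\sum_{A\cdot\Sigma=1}\GW^X_{0,2,A}(\alpha,\beta).
\end{equation}
Over a field, our result reads as follows.

\begin{theorem}\label{T:intro}
Let $\Sigma\subset X$ be any symplectic hyperplane section, and consider
\[
xc-\ell\colon H_*(W;\Bbbk)[x]\longrightarrow H^*(W;\Bbbk)[x].
\]
There is an isomorphism of $\Z/2$-graded $\Bbbk[x]$-modules
\[
SH^*(W;\Bbbk)\cong\coker(xc-\ell)\oplus\ker(xc-\ell)[1],
\]
where $x$ acts on the left by the product with the Borman--Sheridan class. The first summand is a subring, with product induced by the cup product.
\end{theorem}

The full statement is Theorem \ref{T:main}. It holds over $\Z$, and it describes the Floer complex of every positive slope together with the continuation maps. One consequence is the following dichotomy.

\begin{corollary}\label{C:vanishing}
We have $SH^*(W;\Bbbk)=0$ if and only if
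\[
\sum_{A\cdot\Sigma=1}\GW^X_{0,2,A}(\alpha,[pt])\neq0\quad\text{for some }\alpha\in H_*(W;\Bbbk).
\]
Otherwise, the powers of the Borman--Sheridan class are linearly independent. In particular, $SH^*(W;\Bbbk)$ is either zero or infinite-dimensional.
\end{corollary}

The proof uses neither neck-stretching nor virtual techniques. Let $CF(a)$ be the Floer complex of slope $a$, in units where the Reeb flow has period $1$. There are two natural maps $CF(a)\to CF(a+1)$: the continuation map $\cc$, and a map $\bb$ counting cylinders that meet $\Sigma$ once, at a fixed point of the domain. The main step is to show that they fit in an exact triangle
\[
CF(a)\xrightarrow{(-\bb,\cc)}CF(a+1)^{\oplus2}\xrightarrow{\cc+\bb}CF(a+2)\longrightarrow CF(a)[1].
\]
For this, we divide the component of a cylinder normal to $\Sigma$ by a function with one simple zero. The quotient solves an equation without curvature, so an action estimate applies to it. The triangles then reconstruct every $CF(a)$ with $a>0$ from the two maps $CF(-\frac12)\to CF(\frac12)$, which we identify with $c$ and $\ell$.

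\begin{remark}
Apart from \cite{DL}, the closest work is that of Ganatra and Pomerleano \cite{GP1,GP2}. For affine varieties, they identify the first page of the spectral sequence as a ring, allowing normal crossings. For a class of pairs that they call admissible, they express the differential of the orbits of multiplicity one through spheres meeting each component of the divisor at most once. They show that the spectral sequence degenerates when these counts vanish, and they prove finite generation results. The idea that lines control degeneration is thus theirs. Blakey \cite{Bla} lifted the criterion to Floer homotopy types. Theorem \ref{T:main} also covers the case without degeneration, and shows that all the higher differentials are determined by lines.

For a smooth anticanonical divisor in a monotone manifold, Pomerleano and Seidel \cite{PS} compute a deformation of $SH^*(W)$ additively. They leave open the full action of the deformation parameter, which is needed to recover $SH^*(W)$. Periodicity of Floer groups under multiplication by the principal orbit was proved by Uebele \cite{Ueb} under index assumptions, and by Gathercole and Simeonov \cite{GS} for monotone orbifold compactifications.
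\end{remark}

\begin{remark}
Several of our tools are borrowed. The Borman--Sheridan class is studied in \cite{SeiIII,Ton,GP1}. Cylinders with marked points on $\Sigma$, and the compactness argument of Lemma \ref{L:compactness}, are adapted from \cite[Section 2]{PS}. Lemma \ref{L:Stokes} is a form of the integrated maximum principle \cite[Lemma 7.2]{AS}. The change of gauge in Section \ref{S:gauge} is a local variant of Seidel's construction \cite{Sei97}. The final algebraic step is modelled on Beilinson's description of sheaves on $\CP^1$ \cite{Bei}.
\end{remark}

\begin{remark}
We do not determine the whole product on $SH^*(W)$, nor the Batalin--Vilkovisky operator, and we do not treat normal crossings. The remaining products should involve spheres of degree two. For instance, if $\Sigma$ consists of two points in $\CP^1$ there are no lines, and yet the two simple orbits are inverse to each other in $SH^*(\C^*)$.
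\end{remark}

Part 1 fixes the geometry and defines the model complex. Part 2 constructs $\cc$ and $\bb$ and computes them for small slopes. Part 3 proves the exact triangle and deduces the main theorem. Part 4 contains examples.

\part{Setup and the model complex}

\section{The divisor and its lines}

\subsection{A neighborhood of the divisor}
Rescale $\omega$ so that $K=1$. Then $\omega(A)=A\cdot\Sigma$ for all $A\in H_2(X;\Z)$. We use the following normal form \cite[Lemma 2.2]{DL}, which is elementary when $n=1$. The normal bundle $\pi\colon N\to\Sigma$ has a Hermitian connection whose angular form $\Theta$ has integral $1$ on each fibre circle and satisfies $d\Theta=-\pi^*(\omega|_\Sigma)$. A neighborhood of $\Sigma$ in $X$ is identified with a disk bundle $\{y\in N:|y|<r_0\}$. The form $\omega$ has a primitive $\lambda$ on $W$, given in this neighborhood by
\[
\lambda=-\rho\,\Theta,\qquad \rho=e^{-|y|^2}.
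\]
In particular, a map $u$ from a compact oriented surface $S$ with $u(\partial S)\subset W$ satisfies
\begin{equation}\label{E:area}
\int_S u^*\omega=\int_{\partial S}u^*\lambda+u\cdot\Sigma .
\end{equation}

Our convention is $\omega(\cdot,X_H)=dH$. Then $R:=X_\rho$ is the Reeb vector field, with flow $y\mapsto e^{-2\pi it}y$. Fix a compatible almost complex structure $J_\Sigma$ on $\Sigma$ for which all simple spheres are regular. The connection lifts it to a $\C^*$-invariant, $\omega$-compatible structure $J_N$ on $N$, equal to $i$ on the fibres. Away from $\Sigma$,
\begin{equation}\label{E:contact}
\lambda(R)=\rho,\qquad d\rho(R)=0,\qquad \lambda\circ J_N=\frac{d\rho}{4\pi|y|^2}.
\end{equation}
We write a map to $N$ as a pair $(w,\xi)$, where $w$ is a map to $\Sigma$ and $\xi$ is a section of $w^*N$. Fix $0<r_1<r_0$ and set $V=\{|y|\le r_1\}$.

\subsection{Lines}
Let $J_X$ be a compatible almost complex structure on $X$, equal to $J_N$ on $V$ and generic elsewhere. A \emph{line} is a $J_X$-holomorphic sphere $u$ with $u\cdot\Sigma=1$. Let $\LL_j$ be the space of lines with $j$ marked points, not necessarily distinct, modulo reparametrization.

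\begin{lemma}
The space $\LL_j$ is a closed oriented manifold. Its part in class $A$ has dimension $2n+2c_1(A)-6+2j$.
\end{lemma}

\begin{proof}
Every nonconstant holomorphic sphere has positive integer area. Hence lines are simple, and $\LL_j$ is compact by Gromov compactness. Lines that leave $V$ are regular for generic $J_X$ \cite[Chapter 3]{MS}. If a line $(w,\xi)$ lies in $V$, then $w$ has area $1$, so it is simple and regular in $\Sigma$. The linearized operator of $(w,\xi)$ is an extension of that of $w$ by $\bar\partial$ on the degree $1$ bundle $w^*N$. Both are onto.
\end{proof}

The class of the evaluation map $\LL_2\to X\times X$ in $H_*(X\times X;\Z)$ is the sum of the two-point Gromov--Witten classes with $A\cdot\Sigma=1$. By the usual cobordism, it can be computed with any regular compatible almost complex structure.

\subsection{The model complex}
Choose Morse functions $f,f'$ on $W$, equal to $\rho$ near $\Sigma$, with generic metrics. Their descending manifolds $D(p)$ and $D'(q)$ have compact closure in $W$. Let $C_*$ be the integral Morse chain complex of $f$, and $C^*$ the Morse cochain complex of $f'$. They compute $H_*(W)$ and $H^*(W)$. For generic choices, the products $D(p)\times D'(q)$ are transverse to the diagonal of $X$, to $\LL_2$, and to the locus $\LL_1\subset\LL_2$ where the two points coincide. Define even chain maps $c,\ell\colon C_*\to C^*$ by
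\[
c(p)=\sum_q\#\big(D(p)\times_X X\times_X D'(q)\big)\,q,\qquad
\ell(p)=\sum_q\#\big(D(p)\times_X\LL_2\times_X D'(q)\big)\,q .
\]
Isolated points are counted, with the same orientation rule in both formulas. These maps induce \eqref{E:forms} on homology.

\begin{definition}\label{D:model}
The \emph{model complex} is the $\Z/2$-graded complex of $\Z[x]$-modules
\[
P=C^*[x]\oplus C_*[x][1],\qquad d(\eta,\alpha)=\big(d\eta+(xc-\ell)\alpha,\,-\partial\alpha\big).
\]
For $k\ge0$, the subcomplex $P_k$ consists of the pairs with $\deg_x\eta\le k$ and $\deg_x\alpha\le k-1$.
\end{definition}

Thus $P_0=C^*$. For $k\ge1$, the quotient $P_k/P_{k-1}$ is the cone of $c$, which computes $H^*(Y)$ by Lefschetz duality.

\part{Moduli spaces and Floer complexes}

\section{Floer solutions with a point on the divisor}\label{S:Floer}

\subsection{Data and solutions}
All slopes will lie in $\frac12+\Z$. A \emph{Floer datum of slope $a$} is a pair $(H_t,J_t)_{t\in S^1}$ on $X$, with $J_t$ compatible, such that $H_t=a\rho+\text{const}$ and $J_t=J_N$ near $\Sigma$. We require the $1$-periodic orbits in $W$ to be nondegenerate. The other $1$-periodic orbits are the points of $\Sigma$, which form a Morse--Bott family. An orbit $\gamma$ in $W$ has action
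\[
\A(\gamma)=\int_{S^1}\gamma^*\lambda-H_t(\gamma)\,dt .
\]

A \emph{domain} is a punctured Riemann sphere $S$ with the following decorations. Each puncture has a Floer datum and a cylindrical end, and is an \emph{input} ($s\to+\infty$) or an \emph{output} ($s\to-\infty$). There are $m\in\{0,1\}$ \emph{divisor points} $z_0$. There are $e\ge0$ \emph{anchors} $z_1,\dots,z_e$, each labelled by a descending manifold of $f$ or $f'$. All these points are distinct. The domain is \emph{admissible} if its slopes satisfy
\begin{equation}\label{E:admissible}
\sum_{\rm outputs}a-\sum_{\rm inputs}a+e\ \ge\ m,
\end{equation}
with strict inequality when there are no punctures.

A \emph{perturbation datum} on $S$ consists of a form $K\in\Omega^1(S,C^\infty(X))$ and compatible almost complex structures $(J_z)_{z\in S}$, subject to three conditions.
\begin{itemize}
\item On each end, $(K,J)$ converges to $(H_t\,dt,J_t)$ with all derivatives, faster than any exponential.
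\item On a neighborhood of $\Sigma$ that is independent of $z$, we have $J_z=J_N$ and $X_K=R\otimes\beta$. Here $\beta\in\Omega^1(S)$ equals $a\,dt$ far along an end of slope $a$.
\item If $m=1$, then $J_{z_0}=J_X$.
\end{itemize}

\begin{definition}
A \emph{solution} is a map $u\colon S\to X$ with
\begin{equation}\label{E:Floer}
(du-X_K)^{0,1}=0,
\end{equation}
which converges at the punctures to orbits in $W$ and sends each anchor to its descending manifold. We require $u\cdot\Sigma=m$, and $u(z_0)\in\Sigma$ if $m=1$.
\end{definition}

Near $\Sigma$, equation \eqref{E:Floer} for $u=(w,\xi)$ says that $w$ is $J_\Sigma$-holomorphic and
\begin{equation}\label{E:normal}
\bar\partial\xi+2\pi i\,\beta^{0,1}\xi=0 .
\end{equation}
By the similarity principle, either $u$ lies in $\Sigma$ or its intersections with $\Sigma$ are isolated and positive. So a solution with $m=0$ lies in $W$, and a solution with $m=1$ meets $\Sigma$ only at $z_0$, transversely.

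\subsection{Compactness}
We consider solutions for one perturbation datum, for a path of data, and for the family obtained by gluing admissible domains along ends with neck length tending to infinity. In the last case, the glued domain must also be admissible; in particular it has $m\le1$.

\begin{lemma}\label{L:compactness}
A sequence of solutions with fixed asymptotics has a subsequence converging to a broken map, all of whose breaking orbits lie in $W$. One of the following holds.
\begin{enumerate}
\item There is no sphere bubble. The component containing $z_0$ meets $\Sigma$ once, at $z_0$, and all other components lie in $W$.
\item We have $m=1$, and there is a single sphere bubble, which is a line attached at $z_0$. All other components lie in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The energy is bounded, by \eqref{E:area}. Gromov--Floer compactness in $X$ gives a limit with components $u^j\colon S^j\to X$, to which trees of spheres are attached. Each $S^j$ is either one of the given domains or a Floer cylinder with no special points. So it satisfies \eqref{E:admissible} for its own numbers $m^j$ and $e^j$.

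Fill in the punctures at which $u^j$ converges to a point of $\Sigma$. Let $n^j$ be the intersection number with $\Sigma$ of the filled map together with its bubbles. Gromov convergence preserves intersection numbers, so $\sum n^j=m$. Set
\[
\iota^j=n^j+\sum_{\text{filled outputs}}a-\sum_{\text{filled inputs}}a .
\]
Filled punctures come in pairs, consisting of an input and an output of equal slope. Hence $\sum\iota^j=m=\sum m^j$. We claim that $\iota^j\ge m^j$ for each $j$. Note that every nonconstant sphere contributes its area, which is at least $1$.

Suppose that $u^j$ lies in $\Sigma$. Then it extends to a $J_\Sigma$-holomorphic sphere, and all its punctures are filled. Each anchor carries a nonconstant bubble, because the descending manifolds stay away from $\Sigma$. So $n^j\ge e^j$, and the claim follows from \eqref{E:admissible}.

Suppose that $u^j$ does not lie in $\Sigma$. Near a filled puncture, $w$ extends holomorphically, and $e^{-2\pi as}\xi$ is holomorphic by \eqref{E:normal}. Since $\xi$ is bounded, this section is meromorphic at the puncture. Thus $\xi$ is asymptotic to a nonzero multiple of $e^{2\pi(a-k)s}e^{-2\pi ikt}$ for some $k\in\Z$. At an input, $\xi\to0$ forces $k>a$, and the puncture contributes $k$ to $n^j$. At an output it forces $k<a$, and the contribution is $-k$. In both cases the contribution to $\iota^j$ is $|k-a|>0$. If $z_0\in S^j$, then either $u^j(z_0)\in\Sigma$ or there is a bubble at $z_0$, and this contributes at least $1$. All other intersections and bubbles contribute positively. This proves the claim.

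It follows that $\iota^j=m^j$ for all $j$. So a component that does not lie in $\Sigma$ has no filled puncture. By connectedness, either all the $u^j$ lie in $\Sigma$ or none does. The first case is impossible if $S$ has a puncture, since the asymptotic orbits lie in $W$. It is also impossible if $S$ is closed, since then $m=\sum n^j\ge e>m$. The equalities $\iota^j=m^j$ now leave only the two stated possibilities.
\end{proof}

\begin{lemma}\label{L:nobubbles}
For generic data, the spaces of solutions are regular, and case (2) of Lemma \ref{L:compactness} does not occur in spaces of dimension $d\le1$.
\end{lemma}

\begin{proof}
Take the neighborhood of $\Sigma$ on which the data are prescribed to be disjoint from the orbits in $W$ and from the descending manifolds. Every solution leaves it. The usual arguments \cite{FHS,MS} then give regularity. They also apply to solutions on the same domain with $z_0$ forgotten and $m=0$, and make their evaluation at $z_0$ transverse to $\LL_1\to X$.

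In case (2), let $A$ be the class of the bubble. Removing it and forgetting the condition at $z_0$ leaves a possibly broken solution, in a space of dimension at most $d+2-2c_1(A)$. Its value at $z_0$ lies on a line of class $A$. These configurations form a fibre product of dimension at most
\[
\big(d+2-2c_1(A)\big)+\big(2n+2c_1(A)-4\big)-2n=d-2<0. \qedhere
\]
\end{proof}

\subsection{The operations}
By the last two lemmas, spaces of dimension at most $1$ degenerate only in the ways familiar from Floer theory on exact manifolds. We use the standard gluing theorems and the standard orientations by orientation lines, as in \cite{Abo}. The condition $u(z_0)\in\Sigma$ is given the complex coorientation. Counting rigid solutions then defines chain maps over $\Z$. They are independent of the perturbation datum and compatible with gluing, up to chain homotopy.

Let $CF(H)$ be the complex generated by the orbits of $H$ in $W$, with differential counting Floer cylinders in $W$. The cylinder $Z=\R\times S^1$, with input slope $a$, output slope $a'$ and no anchors, gives even chain maps
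\[
\cc\quad(m=0,\ a'\ge a)\qquad\text{and}\qquad \bb\quad(m=1,\ a'\ge a+1).
\]
Gluing gives
\begin{equation}\label{E:relations}
\cc\cc\simeq\cc,\qquad \cc\bb\simeq\bb\simeq\bb\cc .
\end{equation}
When $a'=a$, the map $\cc$ is a homotopy equivalence. We may therefore write $CF(a)$ for $CF(H)$, and $\cc,\bb\colon CF(a)\to CF(a+1)$ are well defined in the homotopy category. We write $HF^*(a)$ for the cohomology of $CF(a)$.

Near $\Sigma$, our Hamiltonians are linear in the Liouville coordinate $\rho$, and $J_N$ is cylindrical. For $m=e=0$ and $d\beta\le0$, the maximum principle shows that our solutions are the usual ones in the completion of $W$. Hence
\[
SH^*(W;\Lambda)=\varinjlim_{\cc} H^*\big(CF(a)\otimes\Lambda\big)
\]
for every commutative ring $\Lambda$, and pairs of pants with $m=0$ define the usual product.

The \emph{Borman--Sheridan class} $\BS\in SH^{\rm even}(W;\Z)$ is defined by the plane with one output of slope $\frac32$ and with $m=1$. Gluing this plane to an input of a pair of pants gives a cylinder with $m=1$. So $\bb$ induces multiplication by $\BS$ on $SH^*(W;\Lambda)$.

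\section{The slopes $-\frac12$ and $\frac12$}

We use three maps of Piunikhin--Salamon--Schwarz type \cite{PSS}, all defined by planes with $m=0$:
\[
\Psi_-\colon C_*\to CF(-\tfrac12),\qquad
\Psi_+\colon CF(\tfrac12)\to C^*,\qquad
\Psi\colon C^*\to CF(\tfrac12).
\]
For $\Psi_-$, the plane has an output of slope $-\frac12$ and an anchor on $D(p)$. For $\Psi_+$, it has an input of slope $\frac12$ and an anchor on $D'(q)$. In both cases the left side of \eqref{E:admissible} is $\frac12$.

For $\Psi$, the plane has an output of slope $\frac12$, and the origin is constrained to an ascending manifold of $f'$. This domain is admissible without the constraint. So Lemma \ref{L:compactness} keeps the image of the origin in a compact subset of $W$, and the count is defined. The map $\Psi$ induces the canonical unital ring homomorphism $H^*(W;\Lambda)\to SH^*(W;\Lambda)$; see \cite{Rit}.

\begin{proposition}\label{P:small}
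The maps $\Psi_\pm$ are homotopy equivalences, $\Psi$ is a homotopy inverse of $\Psi_+$, and
\[
\Psi_+\,\cc\,\Psi_-\simeq c,\qquad \Psi_+\,\bb\,\Psi_-\simeq\ell .
\]
\end{proposition}

\begin{proof}
Gluing the planes that define $\Psi_+\Psi$ gives a sphere with $e=1$ and $m=0$, which is admissible. Deform its datum to $(0,J_X)$. The solutions then have area $0$, so they are constant maps into the intersection of an ascending and a descending manifold of $f'$. The rigid ones are the critical points. Thus $\Psi_+\Psi\simeq\mathrm{id}$.

There is no Reeb orbit of period at most $\frac12$, so $HF^*(\frac12)\cong H^*(W;\Z)$ \cite{Vit}. Hence $\Psi_+$ induces a surjection between isomorphic finitely generated abelian groups, which must be an isomorphism. A quasi-isomorphism of complexes of free abelian groups is a homotopy equivalence. The substitution $(s,t)\mapsto(-s,-t)$ identifies $CF(-\frac12)$ with the dual of $CF(\frac12)$. Up to signs, it identifies $\Psi_-$ with the transpose of the map $\Psi_+$ for the function $f$. So $\Psi_-$ is a homotopy equivalence too.

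The two triple compositions glue to spheres with $e=2$ and $m\in\{0,1\}$, which are admissible, as are the intermediate planes. Again deform the datum to $(0,J_X)$. For $m=0$ we obtain the constant maps to $D(p)\cap D'(q)$, which define $c$. For $m=1$ we obtain parametrized lines $u$ with
\[
u(z_0)\in\Sigma,\qquad u(z_1)\in D(p),\qquad u(z_2)\in D'(q).
\]
A line through a point of $W$ meets $\Sigma$ exactly once, transversely and positively. Therefore a line with two distinct marked points over $W$ has a unique such parametrization, and this correspondence preserves the complex orientations. The marked points are distinct on the isolated points of $D(p)\times_X\LL_2\times_X D'(q)$, because $\LL_1\subset\LL_2$ has codimension two. So the count is $\ell$.
\end{proof}

\part{The exact triangle}

\section{Three consecutive slopes}

We work in the homotopy category of $\Z/2$-graded complexes of free abelian groups. In it, every short exact sequence gives an exact triangle. This section proves the following result.

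\begin{proposition}\label{P:triangle}
For every $a\in\frac12+\Z$ there is an exact triangle
\[
CF(a)\xrightarrow{(-\bb,\cc)}CF(a+1)\oplus CF(a+1)\xrightarrow{\cc+\bb}CF(a+2)\longrightarrow CF(a)[1].
\]
\end{proposition}

By \eqref{E:relations}, we are free to choose convenient data. We will arrange that both maps $\cc$ are inclusions, that $\bb$ commutes with them strictly, and that $\bb$ is an isomorphism on the quotients.

\subsection{The Hamiltonians}
Fix $0<r_2<r_1$, and call $\{r_2\le|y|\le r_1\}$ the \emph{shell}. Let $H^0$ and $G^0$ be Hamiltonians with nondegenerate orbits in $W$, equal on $V$ to $a\rho$ and $(a+1)\rho$ respectively. Their orbits in $W$ lie outside $V$, and we call them \emph{old}.

Let $g$ be a smooth convex function of $\rho$ that vanishes for $|y|\ge r_2$, has $g'=1$ near $\Sigma$, and has $g'=\frac12$ at a single value $\rho_*$. The $1$-periodic orbits of $a\rho+g$ in $V\setminus\Sigma$ fill the level $\rho=\rho_*$. Their action is $\rho_*g'(\rho_*)-g(\rho_*)$, which is positive by convexity. Perturb $g$ slightly near this level to a time-dependent function $g_t\ge0$, so that these orbits are replaced by finitely many nondegenerate ones, still of positive action. Extending $g_t$ by zero, set
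\[
H^1_t(y)=H^0_t(y)+g_t(y),\qquad G^1_t(y)=G^0_t(y)+g_t(e^{2\pi it}y).
\]
These have slopes $a+1$ and $a+2$. Their orbits in $W$ are the old ones, together with \emph{new} ones in $\{|y|<r_2\}$. The formula
\[
\gamma^\sharp(t)=e^{-2\pi it}\gamma(t)
\]
is a bijection from the new orbits of $H^1$ to those of $G^1$. Since $\lambda(R)=\rho$, we have
\begin{equation}\label{E:actions}
\A(\gamma^\sharp)=\A(\gamma)>0 .
\end{equation}

For all four Hamiltonians we use the same $J_t$, equal to $J_N$ on the shell and near $\Sigma$. It is unconstrained near the orbits in $W$, so a generic choice is regular \cite{FHS}.

\subsection{An action estimate}
Let $\theta\colon Z\to S^1$ be smooth, with $\theta=t$ for $|s|\gg0$. Let $(L_z)_{z\in Z}$ be functions on $V$, independent of $s$ for $|s|\gg0$ and equal to a fixed multiple of $\rho$ on the shell. Assume that
\[
d_ZL\wedge d\theta\le0,
\]
where $d_Z$ is the derivative in $z$. Let $(J_z)$ be compatible almost complex structures on $V$, equal to $J_N$ on the shell.

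\begin{lemma}\label{L:Stokes}
Let $r_2<r<r_1$, and let $Z'\subset Z$ be a subsurface that is closed as a subset and has compact boundary. Suppose that $v\colon Z'\to\{0<|y|\le r\}$ solves
\[
(dv-X_L\otimes d\theta)^{0,1}=0,
\]
and that $|v|=r$ and $d|v|\ne0$ along $\partial Z'$. If $Z'$ contains the end $s\to\pm\infty$, assume that $v$ converges there to an orbit outside $\Sigma$, and let $\A_\pm$ be its action. Otherwise put $\A_\pm=0$. Then $\A_+\ge\A_-$. Equality implies $\partial Z'=\emptyset$ and $dv=X_L\otimes d\theta$.
\end{lemma}

\begin{proof}
The form $\eta=dv-X_L\otimes d\theta$ is complex linear, so
\[
\tfrac12|\eta|^2\,ds\wedge dt=\omega\big(\eta(\partial_s),\eta(\partial_t)\big)\,ds\wedge dt
=d\big(v^*\lambda-L(v)\,d\theta\big)+d_ZL\wedge d\theta .
\]
On the shell we have $L=\lambda(X_L)$. Stokes's theorem therefore gives
\[
\tfrac12\int_{Z'}|\eta|^2\ \le\ \A_+-\A_-+\int_{\partial Z'}\lambda\circ\eta .
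\]
If $\nu$ is the outward normal, then $i\nu$ is positively tangent to $\partial Z'$. By \eqref{E:contact},
\[
\lambda\big(\eta(i\nu)\big)=\lambda\big(J_N\eta(\nu)\big)=\frac{d\rho(dv(\nu))}{4\pi r^2}<0,
\]
since $|v|$ increases in the direction $\nu$. Both assertions follow.
\end{proof}

\begin{lemma}\label{L:inclusion}
The old orbits span subcomplexes $CF(H^0)\subset CF(H^1)$ and $CF(G^0)\subset CF(G^1)$. The inclusions represent $\cc$.
\end{lemma}

\begin{proof}
Let $\chi(s)$ be nonincreasing, and equal to $0$ or $1$ near each end. Consider a solution $u$ in $W$ for the datum $\big((H^0+\chi g_t)\,dt,J_t\big)$, with old input. Apply Lemma \ref{L:Stokes} with $\theta=t$, $L=a\rho+\chi g_t$ and $Z'=u^{-1}\{|y|\le r\}$, for a regular value $r$. Here $\A_+=0$ and $\A_-\ge0$, so equality holds and $\partial Z'=\emptyset$. Since $Z'\ne Z$, it is empty. Thus $u$ avoids the support of $g_t$.

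Consequently the solutions with old input do not depend on $\chi$: they are the Floer cylinders of $H^0$. Taking $\chi\equiv1$ proves the first assertion. If $\chi$ decreases from $1$ to $0$, the solutions are regular and the rigid ones are the stationary cylinders, which proves the second. The argument for $G^0$ and $G^1$ is identical.
\end{proof}

\subsection{A change of gauge}\label{S:gauge}
Let $\Delta\subset Z$ be a small closed disk centered at $z_0$. Choose a smooth function $\sigma\colon Z\to\C$ such that
\begin{itemize}
\item $\sigma=1$ for $s\gg0$ and $\sigma=e^{-2\pi it}$ for $s\ll0$;
\item $|\sigma|\le1$, with equality outside $\Delta$;
\item $z_0$ is the only zero of $\sigma$, and $\sigma=z-z_0$ near it.
\end{itemize}
It exists because the winding numbers $0$ and $-1$ at the two ends differ by the order of the zero. Let $\beta_\sigma$ be the real $1$-form with
\[
-2\pi i\,\beta_\sigma^{0,1}=\bar\partial\sigma/\sigma .
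\]
It vanishes near $z_0$. Outside $\Delta$ it satisfies $-2\pi i\beta_\sigma=d\sigma/\sigma$, so it is $0$ for $s\gg0$ and $dt$ for $s\ll0$. Choose also $\theta\colon Z\to S^1$ that is constant near $\Delta$ and equals $t$ outside a larger disk.

For $j=0,1$, define on $Z\times V$
\begin{equation}\label{E:K}
K^j=\rho\,(a\,d\theta+\beta_\sigma)+j\,g_{\theta(z)}\big(\sigma(z)^{-1}y\big)\,d\theta .
\end{equation}
The last term is taken to be zero over $\Delta$, where $d\theta=0$. The form $K^j$ agrees with $H^j\,dt$ at the input and with $G^j\,dt$ at the output. Extend $K^0$ and $K^1$ by the same form outside $V$. For both, use a family $J_z$ that equals $J_N$ on the shell and near $\Sigma$, and equals $J_X$ for $z$ near $\Delta$. These are perturbation data on $Z$ with $m=1$.

Every new orbit $\gamma$ of $H^1$ gives a solution for $K^1$, namely
\[
u_\gamma(z)=\sigma(z)\,\gamma(\theta(z)),
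\]
as \eqref{E:gauged} below shows. It has input $\gamma$ and output $\gamma^\sharp$.

\begin{lemma}\label{L:gauge}
Let $u$ be a solution for $K^j$, with input $\gamma_+$ and output $\gamma_-$.
\begin{enumerate}
\item If $\gamma_+$ is old, then $\gamma_-$ is old, and $K^0=K^1$ near the graph of $u$.
\item If $\gamma_+$ and $\gamma_-$ are new, then either $\A(\gamma_-)<\A(\gamma_+)$ or $u=u_{\gamma_+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the preimage of the interior of $V$, write $u=(w,\xi)$ and set
\[
v=\sigma^{-1}u=(w,\xi/\sigma).
\]
Near $z_0$, the section $\xi$ is holomorphic with a simple zero, and it has no other zeros. So $v$ is a smooth map to $N\setminus\Sigma$. We claim that
\begin{equation}\label{E:gauged}
(dv-X_L\otimes d\theta)^{0,1}=0,\qquad L_z=a\rho+j\,g_{\theta(z)},
\end{equation}
for the almost complex structures given by $J_N$ near $\Delta$ and by $\sigma(z)^*J_z$ outside $\Delta$.

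Near $\Delta$ we have $d\theta=0$. There $\xi$ and $\sigma$ both solve \eqref{E:normal} with $\beta=\beta_\sigma$, so $\xi/\sigma$ is holomorphic. Outside $\Delta$, multiplication by $\sigma(z)$ is a symplectomorphism preserving $\rho$, and $du=\sigma_*dv+R\otimes\beta_\sigma$. Hence $du-X_{K^j}=\sigma_*(dv-X_L\otimes d\theta)$ there. This proves the claim. The new almost complex structures are compatible and equal $J_N$ on the shell. Also $d_ZL\wedge d\theta=0$, since $L$ depends on $z$ only through $\theta$.

Take a regular value $r\in(r_2,r_1)$ of $|v|$, and let $Z'=\{|v|\le r\}$. Since $|u|\le|v|$, this set is closed in $Z$, and it is a subsurface with boundary $\{|v|=r\}$. Outside $\Delta$ we have $|v|=|u|$. So $\partial Z'$ is compact, and $Z'$ contains an end exactly when the orbit at that end is new. By \eqref{E:actions}, the limits of $v$ have the same actions as those of $u$. We can now apply Lemma \ref{L:Stokes}.

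In case (1), $\A_+=0\le\A_-$, so $Z'$ is empty as in the proof of Lemma \ref{L:inclusion}. Hence $\gamma_-$ is old. The support of $K^1-K^0$ lies in $(Z\setminus\Delta)\times\{|y|\le r_2\}$, which the graph of $u$ therefore misses. In case (2), either the action drops, or $Z'=Z$ and $dv=X_L\otimes d\theta$. The last equation determines $v$ from its positive end, and gives $v=\gamma_+\circ\theta$.
\end{proof}

\begin{lemma}\label{L:regular}
Each $u_\gamma$ is regular and rigid. The conclusions of Lemma \ref{L:nobubbles} hold for generic data of the form described above.
\end{lemma}

\begin{proof}
Let $v=\gamma\circ\theta$. The linearized flow along $\gamma$ defines a symplectic connection over $S^1$. It pulls back to a flat connection $\nabla$ on $v^*TX$, and the linearization of \eqref{E:gauged} at $v$ is $\zeta\mapsto(\nabla\zeta)^{0,1}$. This operator has index $0$, because $\theta$ is homotopic to $t$ relative to the ends. An element of its kernel decays exponentially and satisfies
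\[
|\nabla\zeta|^2\,ds\wedge dt=d\big(\omega(\zeta,\nabla\zeta)\big).
\]
So it is parallel, and hence zero.

Multiplication by $\sigma$ gives a complex bundle map $v^*TX\to u_\gamma^*TX$. Away from $z_0$, it is an isomorphism intertwining the linearized operators. Near $z_0$ the projection to $\Sigma$ is constant, so both operators are the standard $\bar\partial$. There the bundle map is the identity on the horizontal summand and multiplication by $z-z_0$ on the vertical line. It follows that the operator of $u_\gamma$ has index $2$. It also follows that an element of its kernel which is tangent to $\Sigma$ at $z_0$ comes from the kernel at $v$, and so vanishes. With the constraint at $z_0$ imposed, the linearized problem is therefore injective of index $0$. This proves the first assertion.

For the second, let $u$ satisfy \eqref{E:Floer} for $K^j$, with limits in $W$ and with $u\cdot\Sigma$ equal to $0$ or $1$. If its input is old, an open subset of $Z$ is mapped outside $V$, where $K$ can be varied freely. Suppose that its input $\gamma$ is new. Far along the positive end, $J_z$ can be varied freely near $\gamma$, and such variations are effective wherever $du\ne X_K$. If $du=X_K$ on a whole positive half-cylinder, then $u=u_\gamma$ there, hence everywhere by unique continuation. So for every $u$ other than the $u_\gamma$, the allowed variations produce arbitrary inhomogeneous terms on an open subset of $Z$. As usual, this makes the universal moduli space regular and its evaluation at $z_0$ a submersion. That is all the proof of Lemma \ref{L:nobubbles} needs.
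\end{proof}

\begin{proof}[Proof of Proposition \ref{P:triangle}]
The data $K^j$ define chain maps $\bb^j\colon CF(H^j)\to CF(G^j)$ representing $\bb$. By Lemma \ref{L:gauge}(1), the restriction of $\bb^1$ to $CF(H^0)$ is $\bb^0$. By Lemmas \ref{L:gauge}(2) and \ref{L:regular}, a new orbit $\gamma$ satisfies
\[
\bb^1(\gamma)=\pm\gamma^\sharp+(\text{new orbits of smaller action})+(\text{old orbits}).
\]
So $\bb^1$ induces an isomorphism $CF(H^1)/CF(H^0)\to CF(G^1)/CF(G^0)$. Equivalently, the sequence
\[
0\to CF(H^0)\xrightarrow{(-\bb^0,\,\mathrm{incl})}CF(G^0)\oplus CF(H^1)\xrightarrow{\mathrm{incl}+\bb^1}CF(G^1)\to0
\]
is exact. The inclusions represent $\cc$ by Lemma \ref{L:inclusion}, and $G^0$ and $H^1$ both have slope $a+1$.
\end{proof}

\section{A formula for symplectic homology}

Recall the complexes $P_k\subset P$ of Definition \ref{D:model}.

\begin{theorem}\label{T:main}
Let $\Sigma\subset X$ be any symplectic hyperplane section.
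\begin{enumerate}
\item For $k\ge0$ there are homotopy equivalences $\Phi_k\colon P_k\to CF(k+\frac12)$ over $\Z$, with
\[
\Phi_{k+1}|_{P_k}\simeq\cc\,\Phi_k,\qquad \Phi_{k+1}\circ x\simeq\bb\,\Phi_k .
\]
\item For every commutative ring $\Lambda$, they induce an isomorphism
\[
H^*(P\otimes\Lambda)\cong SH^*(W;\Lambda),
\]
under which $x$ acts as multiplication by $\BS$.
\item The inclusion $C^*[x]\subset P$ induces the ring homomorphism $H^*(W;\Lambda)[x]\to SH^*(W;\Lambda)$ that extends the canonical one and sends $x$ to $\BS$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k\ge0$, let $i_k,x_k\colon P_k\to P_{k+1}$ be the inclusion and multiplication by $x$. Put $P_{-1}=C_*$, $i_{-1}=c$ and $x_{-1}=\ell$. For every $k\ge0$, the maps
\begin{equation}\label{E:Ptriangle}
P_{k-1}\xrightarrow{(-x_{k-1},\,i_{k-1})}P_k\oplus P_k\xrightarrow{i_k+x_k}P_{k+1}
\end{equation}
extend to an exact triangle. For $k=0$, this holds because $P_1$ is by definition the cone of $(-\ell,c)$. For $k\ge1$, the sequence \eqref{E:Ptriangle} is short exact. Indeed, $P_{k+1}=P_k+xP_k$ and $P_k\cap xP_k=xP_{k-1}$.

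Set $\Phi_{-1}=\Psi_-$ and $\Phi_0=\Psi$. Suppose that $\Phi_{k-1}$ and $\Phi_k$ are homotopy equivalences with
\[
\Phi_k\,i_{k-1}\simeq\cc\,\Phi_{k-1},\qquad\Phi_k\,x_{k-1}\simeq\bb\,\Phi_{k-1}.
\]
For $k=0$ this is Proposition \ref{P:small}. Then $\Phi_{k-1}$ and $\Phi_k\oplus\Phi_k$ identify the first arrow of \eqref{E:Ptriangle} with the first arrow in Proposition \ref{P:triangle}, for $a=k-\frac12$. Such an identification extends to an isomorphism of exact triangles. Its third component is a homotopy equivalence $\Phi_{k+1}$ with $\Phi_{k+1}i_k\simeq\cc\,\Phi_k$ and $\Phi_{k+1}x_k\simeq\bb\,\Phi_k$. This proves (1) by induction.

For (2), tensor with $\Lambda$ and take the direct limit of the cohomology groups. By (2), the map in (3) sends $\eta x^j$ to $\Psi(\eta)\,\BS^j$. It is a ring homomorphism because $\Psi$ induces one and the even class $\BS$ is central.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
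The long exact sequence of the cone gives
\[
0\to\coker(xc-\ell)\to SH^*(W;\Bbbk)\to\ker(xc-\ell)[1]\to0 .
\]
The kernel is a submodule of a free $\Bbbk[x]$-module, so it is free and the sequence splits. The assertion about the product is Theorem \ref{T:main}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:vanishing}]
Since $H_{2n}(W;\Bbbk)=0$, a class $c\alpha$ has no component in $H^0(W;\Bbbk)$, so it is nilpotent. The component of $\ell\alpha$ in $H^0(W;\Bbbk)=\Bbbk$ is the sum in the statement. If this is nonzero, then $\ell\alpha$ is invertible. The relation $\ell\alpha=\BS\cdot c\alpha$ in $SH^*(W;\Bbbk)$ then makes a unit nilpotent, so the ring is zero. If the sum vanishes for all $\alpha$, then the projection $H^*(W;\Bbbk)[x]\to\Bbbk[x]$ factors through $\coker(xc-\ell)$. So the powers of $x$ are linearly independent there.
\end{proof}

Theorem \ref{T:main} also bounds the lengths of the differentials in the spectral sequence.

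\begin{corollary}
Work over a field, and let $r$ be the rank of the intersection form of $W$. For $a>0$, a class in $HF^*(a)$ that vanishes in $SH^*(W)$ already vanishes in $HF^*(a+r+1)$.
\end{corollary}

\begin{proof}
Write $a=k+\frac12$, and replace $C_*$ and $C^*$ by their homology groups. The elements of $P_k$ that are exact in $P_{k+j}$ are the polynomials $(xc-\ell)\sum_{i<k+j}\alpha_ix^i$ of degree at most $k$. The degree condition says that $c\alpha_{i-1}=\ell\alpha_i$ for $i>k$, and the polynomial then depends only on $\alpha_0,\dots,\alpha_k$. The possible values of $\alpha_k$ form the space $M_j$ defined by $M_0=0$ and $M_{j+1}=c^{-1}(\ell M_j)$. These spaces increase, and $M_1=\ker c$ has codimension $r$. So they are constant for $j\ge r+1$.
\end{proof}

\begin{remark}\label{R:grading}
Suppose that $c_1(X)$ is Poincar\'e dual to $\tau[\Sigma]$ for an integer $\tau$. Then the Floer complexes can be $\Z$-graded so that $\cc$ has degree $0$ and $\bb$ has degree $2-2\tau$. The proof respects this grading, with $|x|=2-2\tau$. For $\alpha\in C_j$, the element $(0,\alpha)\in P$ has degree $2n-j+|x|-1$.
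\end{remark}

\part{Examples}

\section{Projective surfaces and blow-ups}

Let $X$ be a simply connected smooth projective surface, and $\Sigma$ a smooth hyperplane section of genus $g\ge1$. Let $Q\subset H_2(X;\Q)$ be the orthogonal complement of $[\Sigma]$, and write $\bar E$ for the orthogonal projection of a class $E$ to $Q$. Define
\[
T\colon Q\to Q,\qquad T\alpha=\sum_E(\alpha\cdot E)\,\bar E,
\]
where $E$ runs over the lines in $X$ of self-intersection $-1$.

\begin{proposition}
We have $SH^*(W;\Q)\cong\Q[x]^{4g+2}\oplus Q$, where $x$ acts on $Q$ by $T$.
\end{proposition}

\begin{proof}
A line of nonnegative self-intersection would make $X$ a plane or a scroll, and our assumptions exclude both. A line of self-intersection at most $-2$ lies in a class of negative expected dimension. The $(-1)$-lines are regular. Hence
\[
\langle\ell\alpha,\beta\rangle=\sum_E(\alpha\cdot E)(\beta\cdot E).
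\]
The rational homology of $W$ lies in degrees $0$ and $2$, and $H_2(W;\Q)\to H_2(X;\Q)$ has image $Q$ and kernel of dimension $2g$. Both forms \eqref{E:forms} factor through $Q$, where $c$ is nondegenerate and $\ell=cT$. So the pencil is the sum of $x-T$ on $Q[x]$ and the zero map on $\Q[x]^{2g+1}$.
\end{proof}

For a cubic surface, $T$ commutes with the Weyl group of $E_6$, so it is a scalar. Its trace is $\sum\bar E^2=27\cdot(-\frac43)$, so $T=-6$ and
\[
SH^*(W;\Q)\cong\Q[x]^6\oplus\big(\Q[x]/(x+6)\big)^6 .
\]

Next let $X$ be the blow-up at a point of any projective manifold $X_0$ of dimension $n\ge2$, with exceptional divisor $E$. Take $\Sigma$ in the very ample class $3H-E$, where $H$ is very ample on $X_0$. In general $X$ is not monotone. A curve not contained in $E$ meets $\Sigma$ at least twice. So the lines are exactly those in $E\cong\CP^{n-1}$, and they are regular. Thus $\LL_2$ represents $[E\times E]$, and $\ell$ has rank one over $\Q$.

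If $X_0$ is a K3 surface, the only nonzero eigenvalue of $T$ is $\bar E^2=-1-1/\Sigma^2$. If $n\ge3$, then $c$ vanishes on $H_2(W;\Q)$, because $W$ is affine. In that case the nonzero class $[E]\in H^2(W;\Q)$ dies in $HF^*(\frac32)$. So the spectral sequence does not degenerate, although $SH^*(W;\Q)\neq0$ by Corollary \ref{C:vanishing}.

\section{The cotangent bundle of $\CP^d$}

Let $X=\CP^d\times\CP^d$, with hyperplane classes $h_1,h_2$, and let $\Sigma$ be a smooth divisor of bidegree $(1,1)$. The completion of $W$ is $T^*\CP^d$. We have $H^*(W;\Z)=\Z[h]/(h^{d+1})$, where $h_1$ restricts to $h$ and $h_2$ to $-h$. The zero section, suitably oriented, is Poincar\'e dual in $X$ to
\[
\vartheta=\sum_{i=0}^d h_1^i(-h_2)^{d-i},
\]
and the classes $h_1^j\vartheta$ with $0\le j\le d$ correspond to a basis of $H_*(W;\Z)$. These groups are free, so $c$ and $\ell$ are determined up to homotopy by their effect on homology.

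There is one line through two points of $\CP^d$. So the lines in the first factor act on $H^*(X)$ by extracting the coefficient of $h_1^d$, and those in the second by extracting the coefficient of $h_2^d$. This gives
\[
c(h_1^j\vartheta)=(d+1)h^{d+j},\qquad \ell(h_1^j\vartheta)=\big(1+(-1)^d\big)h^j .
\]
The pencil is therefore multiplication by $\varphi=(d+1)xh^d-1-(-1)^d$ on $\Z[h,x]/(h^{d+1})$. Theorem \ref{T:main} yields the following.

\begin{proposition}
There is a ring isomorphism
\[
SH^{\rm even}(T^*\CP^d;\Z)\cong\Z[h,x]/(h^{d+1},\varphi).
\]
The odd part is zero for even $d$, and is a free $\Z[x]$-module of rank $d$ for odd $d$.
\end{proposition}

For $d=1$, with the grading of Remark \ref{R:grading}, these are the groups found in \cite[Part 4]{DL}. For even $d$ we obtain the whole ring. It is annihilated by $4$, since $\varphi\cdot\big((d+1)xh^d+2\big)=-4$. This agrees with Seidel's observation \cite{SeiK} that the untwisted symplectic homology of $T^*\CP^2$ vanishes over fields of characteristic other than $2$.

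\end{document}
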